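\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{ex}[thm]{Example}
\newtheorem{conv}[thm]{Convention}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bs}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rank}{\operatorname{rank}}
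\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\title{A Calabi--Markus obstruction for compact manifolds\\
locally modelled on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G/H$ be a homogeneous space of reductive type and let $\F=\R$, $\C$ or $\Ha$.
Suppose that a factor $SU(m,1;\F)$ of $H$, with $m\geq 2$, can be enlarged inside $G$ to a group $SU(m+1,1;\F)$ which commutes with the other non-compact factors of $H$.
We prove that no compact manifold is locally modelled on $G/H$.
Nothing is assumed about completeness, the developing map or the holonomy.
The result applies to $U(p+r,1;\F)/(U(p,1;\F)\times U(r;\F))$ for $p\geq 2$ and $r\geq1$, where the cohomological obstruction is usually trivial.
It also determines which reductive homogeneous spaces of a product of groups $SO_o(n_i,1)$ locally model a compact manifold.
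\end{abstract}

\section{Introduction}

Let $H$ be a closed subgroup of a Lie group $G$.
A connected manifold $M$ is \emph{locally modelled on $G/H$} if its universal cover is equipped with a local diffeomorphism to $G/H$ which is equivariant under a homomorphism $\pi_1(M)\to G$.
The basic examples are the Clifford--Klein forms $\Gamma\bs G/H$.
We are concerned with the following question.

\begin{prob}\label{prob:main}
Which homogeneous spaces of reductive type locally model a compact manifold?
\end{prob}

For Clifford--Klein forms much is known.
The oldest obstruction is the phenomenon of Calabi and Markus \cite{CM}.
Kobayashi \cite{Kob89,Kob92} developed it into a maximality principle: $G/H$ has no compact Clifford--Klein form if $H$ is contained in a reductive subgroup of the same real rank whose Riemannian symmetric space has larger dimension.
The strongest recent obstructions are those of Kassel--Tholozan \cite{KT} and Kassel--Morita--Tholozan \cite{KMT}.

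All these arguments start from a properly discontinuous action on $G/H$.
When $H$ is not compact, it is not known whether every compact manifold locally modelled on $G/H$ comes from such an action.
This is the reductive version of the Markus conjecture; see \cite[\S1.4]{KT}.
It holds in Lorentzian constant curvature, by Carri\`ere \cite{Car} and Klingler \cite{Kli}.
The results of \cite{Tho,DGH} in other signatures assume that the manifold is a quotient of an open subset of the model.
The obstructions known to apply to Problem~\ref{prob:main} itself are either cohomological \cite{KO,BL,Mor15,Mor17} or require a large centralizer of $H$ \cite{Zim,LMZ}.

\begin{ex}\label{ex:dS}
A manifold locally modelled on $U(n,1)/(U(n-1,1)\times U(1))$ is a pseudo-K\"ahler manifold of complex index one and constant holomorphic sectional curvature, the sign being that of de Sitter space.
There is no compact Clifford--Klein form, by the Calabi--Markus phenomenon.
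However, the isotropy group has the same rank as its maximal compact subgroup, so the obstruction of \cite{Mor15} is trivial, as is pointed out in the last section of that paper.
The centralizer is compact.
Corollary~\ref{cor:sym} shows that no compact manifold carries this geometry when $n\geq3$.
\end{ex}

We prove that the maximality principle remains true for arbitrary compact manifolds when the enlargement takes place in a classical factor of real rank one.
For $\F=\R,\C,\Ha$, we write $SU(n,1;\F)$ for $SO_o(n,1)$, $SU(n,1)$, $Sp(n,1)$ respectively, and $\su(n,1;\F)$ for its Lie algebra.

\begin{thm}\label{thm:main}
Let $G$ be a linear reductive Lie group and $H$ a closed subgroup.
Assume that there are a closed connected subgroup $H'\subset H$ with $H/H'$ compact, a decomposition $\h'=\h_0\oplus\h_1$ into reductive ideals, and a subalgebra $\fl\subset\g$ containing $\h_0$, such that
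\[
(\fl,\h_0)\simeq\bigl(\su(m+1,1;\F),\,\su(m,1;\F)\bigr)\quad\text{with } m\geq 2,
\qquad [\fl,\h_1]=0 .
\]
Then no compact manifold is locally modelled on $G/H$.
\end{thm}

Here $\su(m,1;\F)$ is embedded as a block, and $\h_1$ may have any real rank.

The proof does not attempt to show that the manifold is complete.
The subalgebra $\fl$ defines a foliation with an invariant transverse volume, whose leaves are modelled on a de Sitter space over $\F$.
We show that the universal cover of a leaf either is the whole model or misses exactly one null hyperplane (Proposition~\ref{prop:dich}).
Both possibilities contradict the finiteness of the volume.

The first application is to symmetric spaces.

\begin{cor}\label{cor:sym}
Let $\F=\R$, $\C$ or $\Ha$, $p\geq2$ and $r\geq1$.
No compact manifold is locally modelled on
\[
U(p+r,1;\F)/(U(p,1;\F)\times U(r;\F)).
\]
\end{cor}

\begin{rem}
The following cases were known.
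\begin{itemize}
\item For $\F=\R$ and $r=1$, this is Klingler's theorem that there is no compact de Sitter manifold \cite{Kli}.
\item For $\F=\R$ and odd $p$, it follows from Morita's obstruction \cite{Mor15,Mor17}.
\end{itemize}
In all other cases $H$ has the same rank as its maximal compact subgroup, and we have not found the statement in the literature.
\end{rem}

There are also many non-symmetric examples.

\begin{cor}\label{cor:nonsym}
Let $m\geq2$ and $r,s\geq0$, and let $H_1$ be a closed connected reductive subgroup of the indicated group.
No compact manifold is locally modelled on $G/H$ if $(G,H)$ is one of the following:
\begin{enumerate}[(1)]
\item $(U(m+1+r,1+s;\F),\ SU(m,1;\F)\times H_1)$, \ $H_1\subset U(r,s;\F)$;
\item $(SL(m+2+r,\F),\ SU(m,1;\F)\times H_1)$, \ $H_1\subset SL(r,\F)$;
\item $(SO(m+2+r,\C),\ SO_o(m,1)\times H_1)$, \ $H_1\subset SO(r,\C)$;
\item $(Sp(m+2+r,\R),\ SU(m,1)\times H_1)$, \ $H_1\subset Sp(r,\R)$;
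\item $(Sp(m+2+r,\C),\ Sp(m,1)\times H_1)$, \ $H_1\subset Sp(r,\C)$;
\item $G$ is complex, and $H$ is connected and locally isomorphic to $SL(2,\R)$.
\end{enumerate}
\end{cor}

Some members of these families are covered by \cite{Zim,LMZ,Mor15}.
For products of real hyperbolic groups we obtain a complete answer to Problem~\ref{prob:main}.

\begin{cor}\label{cor:prod}
Let $G=SO_o(n_1,1)\times\dots\times SO_o(n_k,1)$ with $n_i\geq2$.
Let $H$ be a closed connected subgroup with compact center which is reductive in $G$.
The following are equivalent:
\begin{enumerate}[(i)]
\item some compact manifold is locally modelled on $G/H$;
\item $G/H$ has a compact Clifford--Klein form;
\item the product of some of the factors of $G$ acts properly and transitively on $G/H$.
\end{enumerate}
\end{cor}

If the center of $H$ is not compact, then (i) fails by Benoist--Labourie \cite{BL}.

\begin{rem}
Theorem~\ref{thm:main} gives no new non-existence result for Clifford--Klein forms, because for them its conclusion follows from \cite{Kob92}.
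In particular, it does not decide any open case of Kobayashi's conjecture on standard quotients (see \cite{KMT} for a list).
What it adds is the exclusion of incomplete structures, with arbitrary developing map and holonomy.
\end{rem}

The use of uniform neighbourhoods, which degenerate near the boundary of an incomplete structure, goes back to Carri\`ere \cite{Car} and Klingler \cite{Kli}.
Their convexity argument relies on the boundary consisting of real hypersurfaces, and this fails over $\C$ and $\Ha$.
We replace it by an extremal argument for a Lipschitz constant (Proposition~\ref{prop:one}).
That argument is in the spirit of the familiar procedure of shortening a saddle connection on a flat surface.

\section[Preliminaries and proof of Theorem 1.3]{Preliminaries and proof of Theorem~\ref{thm:main}}

\begin{conv}\label{conv}
We fix $\F$ and $m\geq2$, and put $n=m+1$ and $d=\dim_\R\F$.
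Let $E$ be the right vector space $\F^{n+1}$ with a Hermitian form $\ip{\cdot}{\cdot}$ of signature $(n,1)$, conjugate linear in the first variable.
Put
\[
X=\{v\in E:\ip vv=1\}=SU(n,1;\F)/SU(m,1;\F).
\]
This is a simply connected manifold of dimension $N=d(n+1)-1$.
It carries the pseudo-Riemannian metric $\re\ip{\cdot}{\cdot}$, whose total volume is infinite.

Let $Y$ be the hyperbolic space of negative lines in $E$, and $\partial Y$ the sphere of null lines.
For $s\in Y$, let $\hat s$ be a vector in $s$ with $\ip{\hat s}{\hat s}=-1$.
The distance in $Y$ is given by $\cosh\dist(s,s')=|\ip{\hat s}{\hat s'}|$.
Each $s\in Y$ defines a Euclidean norm on $E$ by
\[
\|w\|_s^2=\ip ww+2|\ip{\hat s}{w}|^2,
\]
and we have $\|w\|_{s'}\leq e^{\dist(s,s')}\|w\|_s$.
We shall use that two distinct null lines are never orthogonal.
\end{conv}

\begin{defn}
An \emph{$X$-foliation} of a manifold $M$ is an atlas with values in $X\times\R^k$ whose changes of charts have the form
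\[
(v,\tau)\longmapsto(g(\tau)v,\ \phi(\tau)),
\]
where $g$ is a smooth map to $SU(n,1;\F)$.
It is \emph{unimodular} if it has a smooth positive transverse density invariant under the maps $\phi$.
\end{defn}

A unimodular $X$-foliation defines a smooth measure $\mu$ on $M$, which is locally the product of the volume of $X$ and the transverse density.

\begin{lem}\label{lem:red}
Under the assumptions of Theorem~\ref{thm:main}, if some compact manifold is locally modelled on $G/H$, then some compact manifold has a unimodular $X$-foliation.
\end{lem}

\begin{proof}
Pull back the bundle $G/H'\to G/H$ by the developing map, and divide by the fundamental group.
The result is a compact manifold $M$, each component of which is locally modelled on $G/H'$.

Since $\fl$ is simple and commutes with $\h_1$, the sum $\fj=\fl+\h_1$ is a direct sum of ideals.
Let $J,L,H_0,H_1$ be the analytic subgroups with Lie algebras $\fj,\fl,\h_0,\h_1$.
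The subgroup $H_1$ acts trivially on $J/H'$, and $L\cap H'=H_0\cdot(L\cap H_1)$, where $L\cap H_1$ is central in $L$.
Thus $J/H'$ is the quotient of $X$ by a central subgroup of $SU(n,1;\F)$, and the action of $J$ is induced by that of $SU(n,1;\F)$.

The translates of $J/H'$ form a $G$-invariant foliation of $G/H'$.
If $T\subset G$ is a small transversal to the cosets of $J$, the map $(z,\tau)\mapsto\tau z$ from $J/H'\times T$ to $G/H'$ gives foliated charts.
In these charts an element of $G$ acts by $(z,\tau)\mapsto(j(\tau)z,\phi(\tau))$ with $j(\tau)\in J$.
Hence $M$ inherits an $X$-foliation.
It is unimodular because $\g$ and $\fj$ are reductive, so that $J$ preserves a density on $\g/\fj$.
\end{proof}

By this lemma, Theorem~\ref{thm:main} is a consequence of the following statement.

\begin{thm}\label{thm:fol}
A non-empty compact manifold has no unimodular $X$-foliation.
\end{thm}

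We first record what compactness says about a single leaf.

\begin{defn}\label{def:framed}
A \emph{framed domain} is a connected manifold $D$ with a local diffeomorphism $f:D\to X$ and a smooth map $s:D\to Y$ such that:
\begin{enumerate}[(1)]
\item $f(y)$ is orthogonal to $s(y)$ for all $y\in D$;
\item the Riemannian metric $\xi\mapsto\|df(\xi)\|_{s(y)}$, $\xi\in T_yD$, is complete;
\item $s$ is $C$-Lipschitz for this metric, for some constant $C$.
\end{enumerate}
\end{defn}

Let $M$ be a compact manifold with an $X$-foliation.
The pairs $(v,s)\in X\times Y$ with $v\perp s$ define a bundle over $M$.
Its fibre is a hyperbolic space, so it has a smooth section, which we fix.
The universal cover $D$ of a leaf has a developing map $f:D\to X$, and the section gives a map $s:D\to Y$.
The metric in (2) is the lift of a leafwise Riemannian metric on $M$, so it is complete.
The leafwise derivative of the section is bounded by compactness.
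Thus \emph{the universal cover of every leaf is a framed domain.}

The next proposition is the main step.
It is proved in Sections~\ref{sec:null}--\ref{sec:dich}.

\begin{prop}\label{prop:dich}
Let $(D,f,s)$ be a framed domain. Exactly one of the following holds.
\begin{enumerate}[(i)]
\item The map $f$ is a diffeomorphism onto $X$.
\item There is a unique null line $u\in\partial Y$ such that $f(D)\cap u^\perp=\emptyset$.
\end{enumerate}
\end{prop}

We also need a standard form of recurrence.

\begin{fact}\label{fact:mtp}
Let $M$ be a compact foliated manifold with a leafwise volume and an invariant transverse density.
Let $A\subset M$ be open.
Suppose that every leaf $\Lambda$ which meets $A$ satisfies $\vol(A\cap\Lambda)<\infty$ and $\vol(\Lambda)=\infty$.
Then $A$ is empty.
\end{fact}

\begin{proof}
Write $\Lambda_x$ for the leaf through $x$.
The set of pairs of points lying in the same leaf is a countable union of Borel pieces with coordinates $(v,v',\tau)$.
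By invariance of the transverse density, the measure $dy\,d\mu(x)$ is $dv\,dv'\,d\tau$ on each piece, so it is symmetric in $x$ and $y$.
Integrate the function equal to $1/\vol(A\cap\Lambda_x)$ if $y\in A$, and to $0$ otherwise.
Integrating first in $y$ gives at most $\mu(M)<\infty$.
Integrating first in $x$ gives $\infty$ unless $\mu(A)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fol}, assuming Proposition~\ref{prop:dich}]
Suppose that the compact manifold $M$ has a unimodular $X$-foliation.

We first show that no leaf is of type (i).
Let $x\in M$, let $D$ be the universal cover of its leaf, and let $y\in D$ lie over $x$.
The set $\Sigma_y=X\cap s(y)^\perp$ is a round unit sphere containing $f(y)$.
Consider the arcs of great circles of length $\pi$ in $\Sigma_y$ which start at $f(y)$.
Let $r(x)$ be the supremum of the lengths in $D$ of their lifts starting at $y$, with $r(x)=\infty$ if one of them does not lift.
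These arcs form a compact family, so the sets $A_k=\{r<k\}$ are open in $M$.

The sphere $\Sigma_y$ meets $u^\perp$ for every $u\in\partial Y$.
Hence $r(x)$ is finite if and only if the leaf of $x$ is of type (i).
Let $D$ be of type (i), and let $y,y'\in D$ lie over $A_k$.
Since $\dim_\F E\geq3$, the spheres $\Sigma_y$ and $\Sigma_{y'}$ intersect.
As $f$ is injective, the distance from $y$ to $y'$ is at most $2k$.
So the preimage of $A_k$ in $D$ is relatively compact.
If it is non-empty, the deck group, which preserves it, is finite.
The leaf then has infinite volume and meets $A_k$ in a set of finite volume.
By Fact~\ref{fact:mtp}, every $A_k$ is empty.

Thus all leaves are of type (ii).
The null lines $u$ define a section of the bundle over $M$ with fibre $\partial Y$, and this section is constant along plaques in the charts.
We claim that it is continuous.
The function $\ip{u'}{\cdot}:X\to\F$ is a submersion along its zero set, for every null vector $u'\neq0$.
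So if a path from $x$ in its leaf develops to a path ending on $u'^\perp$, the same is true, with a slightly modified path, for all pairs near $(x,u')$.
This shows that the complement of the graph of the section is open.
Since $\partial Y$ is compact, the claim follows.

On each plaque, choose a non-zero vector in $u$, still denoted by $u$, and put
\[
\varphi(v)=\log|\ip uv|.
\]
Its pseudo-Riemannian gradient $W$ does not depend on the choices.
It is a leafwise vector field on $M$ which is continuous together with its leafwise derivatives.

Regard $\varphi$ as a function on an open subset of $E$.
It depends only on $d$ real linear forms, whose gradients span the totally isotropic space $u\F$.
It is therefore annihilated by the d'Alembertian of $E$.
In terms of $\varrho=\ip vv^{1/2}$, this operator is $\partial_\varrho^2+N\varrho^{-1}\partial_\varrho+\varrho^{-2}\Delta_X$, and $\varphi=\log\varrho+\varphi|_X$.
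It follows that
\[
\dv W=\Delta_X\varphi=1-N\neq0 .
\]
On the other hand, a partition of unity and the divergence theorem on plaques give $\int_M\dv W\,d\mu=0$.
This is a contradiction.
\end{proof}

\section{Null leaves and their ideal points}\label{sec:null}

Until the end of Section~\ref{sec:dich}, we fix a framed domain $(D,f,s)$.
Paths are assumed to be locally Lipschitz.

\begin{lem}\label{lem:unif}
There are $\varepsilon>0$ and a locally Lipschitz map $\ell$, defined on the pairs $(y,v)\in D\times X$ with $\|v-f(y)\|_{s(y)}<\varepsilon$, such that
\[
\ell(y,v)\in D,\qquad f(\ell(y,v))=v,\qquad \ell(y,f(y))=y,
\]
and $\ell(y,v)$ is at distance at most $1$ from $y$.
\end{lem}

\begin{proof}
Project the segment from $f(y)$ to $v$ radially to $X$.
If $\varepsilon$ is small, this gives a path of $\|\cdot\|_{s(y)}$-length at most $2\varepsilon$.
The choice of $\varepsilon$ is uniform, because $U(n,1;\F)$ is transitive on orthogonal pairs in $X\times Y$.
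Assume also that $2\varepsilon e^{C}<1$.
As long as the lift of the path from $y$ stays within distance $1$ of $y$, its length is at most $2\varepsilon e^C<1$.
By completeness, the whole path lifts.
Let $\ell(y,v)$ be the endpoint of the lift.
\end{proof}

Let $v\in X$, and let $\eta\neq0$ be a null vector orthogonal to $v$.
Then the affine line $v+\eta\F$ lies in $X$.
A \emph{null leaf} with data $(v,\eta)$ is a connected component $Z$ of $f^{-1}(v+\eta\F)$.
Writing $f=v+\eta p$ on $Z$ defines a local diffeomorphism $p:Z\to\F$.
We give $Z$ the flat metric $|dp|$.
Let $\delta_Z$ be the associated path distance, and $\overline Z$ the completion.
The points of $B(Z)=\overline Z\smallsetminus Z$ are the \emph{ideal points} of $Z$.
The map $p$ extends continuously to $\overline Z$.

Choose a null vector $\eta^*$ with $\ip\eta{\eta^*}=1$ and $\ip v{\eta^*}=0$.
The space $V=\{\eta,\eta^*\}^\perp$ is positive definite of dimension $m$ and contains $v$.
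For $y\in Z$, the line $s(y)$ has a unique generator of the form
\[
\sigma=\eta^*+a+\eta c,\qquad a\in V,\ c\in\F .
\]
Define $t>0$ by $\ip\sigma\sigma=-t^2$.
The orthogonality of $f(y)$ and $s(y)$ reads
\begin{equation}\label{eq:orth}
\bar p=-\ip va .
\end{equation}
Put $C_1=\sqrt2\,C$.

\begin{lem}\label{lem:ideal}
The map $a$ is $C_1$-Lipschitz on $Z$, and $\sigma$ is Lipschitz on bounded subsets of $Z$.
For $b\in B(Z)$, the value $\sigma(b)$ of the continuous extension is a null vector.
It is orthogonal to $v+\eta p(b)$ and is not proportional to $\eta$.
\end{lem}

\begin{proof}
The speed of a path of $Z$ for the metric of $D$ is $\|\eta\dot p\|_s=\sqrt2\,|\dot p|/t$.
The square of the speed of its image under $s$ is
\[
t^{-2}\bigl(\ip{\dot\sigma}{\dot\sigma}+t^{-2}|\ip\sigma{\dot\sigma}|^2\bigr).
\]
We have $\ip{\dot\sigma}{\dot\sigma}=|\dot a|^2$ and $\ip\sigma{\dot\sigma}=\dot c+\ip a{\dot a}$.
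So the Lipschitz condition on $s$ gives
\[
|\dot a|^2+t^{-2}\,|\dot c+\ip a{\dot a}|^2\leq C_1^2\,|\dot p|^2 .
\]
Since $t\dot t=-\re\ip\sigma{\dot\sigma}$, both $a$ and $t$ are $C_1$-Lipschitz.
It follows that $c$ is Lipschitz on bounded sets.

Suppose that $t(b)>0$.
Near $b$, the length element of $D$ is then bounded by a multiple of $|dp|$.
A sequence in $Z$ tending to $b$ is a Cauchy sequence in $D$, so it converges in the closed subset $Z$.
This is impossible, and hence $t(b)=0$.
The remaining assertions follow by continuity and from $\ip\eta\sigma=1$.
\end{proof}

We call the line $u(b)=\sigma(b)\F\in\partial Y$ the \emph{direction} of the ideal point $b$.
It is the limit of $s(y)$ as $y\to b$, so it does not depend on the choice of data.

The next lemma moves a path to a nearby null leaf without changing the directions of its ends.

\begin{lem}\label{lem:move}
Let $\gamma$ be a path of finite length in $Z$, whose ends may be ideal points.
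Let $(v',\eta')$ be other data, and define $p'$ along $\gamma$ by
\[
\ip{v'+\eta'p'}{\sigma}=0 .
\]
Assume one of the following:
\begin{enumerate}[(a)]
\item $(v',\eta')$ is close enough to $(v,\eta)$, in a sense depending on $\gamma$;
\item $\eta'=\eta$, $v'\in V$ and $|v'-v|<\varepsilon$.
\end{enumerate}
Then $\gamma'=\ell(\gamma,\,v'+\eta'p')$ is a path of finite length in a null leaf with data $(v',\eta')$.
If an end of $\gamma$ is an ideal point, then the corresponding end of $\gamma'$ is an ideal point with the same direction.
\end{lem}

\begin{proof}
The vector $w=v'+\eta'p'-f(\gamma)$ is orthogonal to $\sigma$, so $\|w\|_s^2=\ip ww$.
In case (b), this equals $|v'-v|^2$.
In case (a), note that $\sigma$ stays in a compact set along $\gamma$ and that $\ip\eta\sigma=1$.
So $p'$ is defined and uniformly close to $p$, and $\ip ww$ is uniformly small.
In both cases Lemma~\ref{lem:unif} applies.
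The path $\gamma'$ has finite length because $p'$ is a Lipschitz function of $\sigma$.

The distance between $s(\gamma)$ and $s(\gamma')$ is at most $C$.
If $s(\gamma)$ tends to $u\in\partial Y$ at one end, then so does $s(\gamma')$.
In particular $\gamma'$ has no limit in $D$ at that end.
\end{proof}

\section{Reduction to almost straight pairs}\label{sec:straight}

We shall prove that all ideal points of a null leaf have the same direction.
Two ideal points need not be joined by a straight segment, and $\overline Z$ need not be locally compact.
The following lemma deals with this.
It holds for any connected manifold with a local diffeomorphism to a Euclidean space.

\begin{lem}\label{lem:straight}
Let $F$ be a Lipschitz map from $B(Z)$ to a Euclidean space, and let $0<\kappa<1$ and $\lambda\geq0$.
Suppose that
\begin{equation}\label{eq:lip}
|F(b)-F(b')|\leq\lambda\,\delta_Z(b,b')
\end{equation}
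holds for all $b,b'\in B(Z)$ with $|p(b)-p(b')|\geq(1-\kappa)\,\delta_Z(b,b')$.
Then \eqref{eq:lip} holds for all $b,b'\in B(Z)$.
\end{lem}

\begin{proof}
Let $\rho$ be the distance to $B(Z)$.
If $\rho(y)\geq h$, then $p$ has an inverse branch on the Euclidean ball of radius $h$ about $p(y)$, sending the center to $y$.
Fix distinct $b,b'\in B(Z)$ and a constant $R\geq16/\kappa$.

Take paths from $b$ to $b'$ through $Z$ whose lengths tend to $\delta_Z(b,b')$, and cut off their ends.
This gives a sequence of numbers $h\to0$, and points $y\to b$, $y'\to b'$ with $\rho(y)=\rho(y')=h$, which are joined inside $\{\rho\geq h\}$ by paths of length $\delta_Z(b,b')+o(1)$.
All symbols $o(1)$ refer to this sequence.

There is a shortest path $\gamma$ from $y$ to $y'$ inside $\{\rho\geq h\}$.
Indeed, one applies the Arzel\`a--Ascoli theorem to the images under $p$ of a minimizing sequence, and lifts the limit by means of the inverse branches.
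We parametrize $\gamma$ by arc length.
Its length is $\delta_Z(y,y')+o(1)$, and it is straight wherever $\rho>h$.

Cut $\gamma$ at times $0=\tau_0<\tau_1<\dots<\tau_k$ as follows.
Let $\tau_{i+1}$ be the first time, not earlier than $\tau_i+Rh$, at which $\rho=h$; if there is none, let it be the final time.
All pieces have length at least $Rh$, except possibly the last.
Call a piece of length $l$ \emph{bent} if the increment $\Delta p$ of $p$ along it satisfies $|\Delta p|<(1-\kappa/2)l$.

We claim that the bent pieces have total length $o(1)$.
A piece is straight after its first $Rh$ units of length, so $|\Delta p|\geq l-2Rh$.
A bent piece therefore has $l<4Rh/\kappa$.
Let $z$ be its image under $p$, and let $z_0$ be the chord with the same endpoints, parametrized affinely.
Put $\nu=\kappa/(8R)$.
The path $(1-\nu)z+\nu z_0$ stays within $\nu l<h/2$ of $z$.
So it lifts to a path in $Z$ with the same endpoints as the piece.
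Its length is at most
\[
(1-\nu)l+\nu|\Delta p|\leq l-\nu\kappa l/2 .
\]
Make this replacement for all bent pieces at once.
The total gain in length is $o(1)$, since $\gamma$ has length $\delta_Z(y,y')+o(1)$.
This proves the claim.

Choose ideal points $b_i$ within $2h$ of $\gamma(\tau_i)$.
If the $i$-th piece is not bent and has length $l\geq Rh$, then $\delta_Z(b_i,b_{i+1})\leq l+4h$ and
\[
|p(b_i)-p(b_{i+1})|\geq(1-\kappa/2)l-4h\geq(1-\kappa)(l+4h).
\]
By assumption, $|F(b_i)-F(b_{i+1})|\leq\lambda(1+4/R)\,l$.
The other pieces contribute $o(1)$ in total, because $F$ is Lipschitz.
Summing and passing to the limit, we get
\[
|F(b)-F(b')|\leq\lambda(1+4/R)\,\delta_Z(b,b').
\]
Finally let $R\to\infty$.
\end{proof}

\begin{prop}\label{prop:one}
All ideal points of a null leaf have the same direction.
\end{prop}

\begin{proof}
For two ideal points $b_1,b_2$ of a null leaf with data $(v,\eta)$, put $\Delta a=a(b_2)-a(b_1)$.
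Let $\Delta a^\perp$ be its component orthogonal to $v$.
Under the identification $V=\eta^\perp/\eta\F$, the vector $\Delta a$ is the class of $\sigma(b_2)-\sigma(b_1)$.
In particular, it is determined by $\eta$ and the two directions.
Let
\[
\lambda=\sup\frac{|\Delta a^\perp|}{\delta_Z(b_1,b_2)},
\]
where the supremum is over all null leaves $Z$ of $D$ and all pairs of distinct ideal points.
The ratio does not change when $\eta$ is rescaled.
By Lemma~\ref{lem:ideal}, $\lambda\leq C_1$.

\medskip
\emph{Step 1: $\lambda=0$.}
Suppose that $\lambda>0$.
Fix a small $\theta\in(0,\varepsilon)$, and let $\kappa>0$ be small.
Apply Lemma~\ref{lem:straight} to the component of $a$ orthogonal to $v$, and rescale $\eta$.
We obtain a null leaf $Z$ and a path $\gamma$ in $Z$, of unit speed and length $1$, joining two ideal points with
\[
|\Delta p|\geq1-\kappa,\qquad \beta:=|\Delta a^\perp|\in[\lambda-\kappa,\lambda].
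\]
Put $\alpha=\ip va$ along $\gamma$.
By \eqref{eq:orth}, $|\dot\alpha|=1$ and $|\Delta\alpha|\geq1-\kappa$.
Let $\zeta=\Delta\alpha/|\Delta\alpha|\in\F$.
Choose the unit vector $e\in V$ orthogonal to $v$ with $\Delta a^\perp=e\beta\zeta$, and put $\psi=\ip ea$.
Then $|\dot\psi|\leq C_1$ and $\Delta\psi=\beta\zeta$.
Moreover,
\[
\int|\dot\alpha-\zeta|^2=2-2|\Delta\alpha|\leq2\kappa,
\qquad\text{hence}\qquad
\int\re\bigl(\overline{\dot\alpha}\,\dot\psi\bigr)\geq\beta-C_1\sqrt{2\kappa}.
\]

Apply Lemma~\ref{lem:move}(b) with $v'=v\cos\theta-e\sin\theta$.
The coordinate of the new path $\gamma'$ satisfies $\overline{p'}=-(\alpha\cos\theta-\psi\sin\theta)$.
Using $|x|\leq(1+|x|^2)/2$, we find that $\gamma'$ has length
\[
\int|\dot\alpha\cos\theta-\dot\psi\sin\theta|
\leq1+\tfrac12C_1^2\theta^2-\bigl(\beta-C_1\sqrt{2\kappa}\bigr)\sin\theta\cos\theta .
\]
The ends of $\gamma'$ have the same directions as those of $\gamma$, so they define the same vector $\Delta a$.
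The unit vector $v\sin\theta+e\cos\theta$ is orthogonal to $v'$.
The component of $\Delta a$ along it has modulus
\[
|\Delta\alpha|\sin\theta+\beta\cos\theta\geq\beta\cos\theta .
\]
By the definition of $\lambda$, the number $\beta\cos\theta$ is at most $\lambda$ times the length of $\gamma'$.
Letting $\kappa\to0$ and dividing by $\lambda$, we obtain
\[
\cos\theta\leq1+\tfrac12C_1^2\theta^2-\lambda\sin\theta\cos\theta .
\]
This is false for small $\theta>0$.

\medskip
\emph{Step 2.}
Let $b_1,b_2$ be ideal points of a null leaf with data $(v,\eta)$, and join them by a path of finite length.
By Step 1, $\Delta a\in v\F$.
Since $\dim_\F V=m\geq2$, there is a unit vector $v'\in V\smallsetminus v\F$ with $|v'-v|<\varepsilon$.
Lemma~\ref{lem:move}(b) and Step 1 give $\Delta a\in v'\F$ as well.
Hence $\Delta a=0$, that is, $\sigma(b_2)-\sigma(b_1)\in\eta\F$.

We have shown that if two ideal points of a null leaf have different directions $u_1,u_2$, then $\eta$ lies in the plane $u_1+u_2$.
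Suppose that this happens.
Every null vector $\eta'$ near $\eta$ is orthogonal to some $v'\in X$ near $v$.
By Lemma~\ref{lem:move}(a), some null leaf with data $(v',\eta')$ has ideal points with directions $u_1$ and $u_2$.
So $\eta'\in u_1+u_2$ for all such $\eta'$.
This is absurd, since the null lines contained in a plane are nowhere dense in $\partial Y$.
\end{proof}

\section[Proof of Proposition 2.6]{Proof of Proposition~\ref{prop:dich}}\label{sec:dich}

We pass from a single null leaf to the whole of $D$.

\begin{lem}\label{lem:leaf}
Let $Z$ be a null leaf with an ideal point of direction $u$.
Let $p_0\in\F$ be the unique solution of $v+\eta p_0\in u^\perp$.
\begin{enumerate}[(1)]
\item A path in $\F\smallsetminus\{p_0\}$ lifts to $Z$ from every point over its origin.
\item $p_0\notin p(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Proposition~\ref{prop:one} and Lemma~\ref{lem:ideal}, every ideal point lies over $p_0$.
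A lift which cannot be continued converges to an ideal point.

(2) If $\F=\R$, then $p$ identifies $Z$ with an open interval, and $p_0$ is an endpoint of it.
Let $d\geq2$.
Then $Z\smallsetminus p^{-1}(p_0)$ is connected, and by (1) it covers $\F\smallsetminus\{p_0\}$.
If a point of $Z$ lies over $p_0$, this covering has a section over a small punctured ball, so it is trivial.
Then $p:Z\to\F$ is an isometry, and $Z$ has no ideal point.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dich}]
The two cases exclude each other, since $X$ meets $u^\perp$ for every $u\in\partial Y$.

\medskip
\emph{Suppose that no null leaf has an ideal point.}
Fix $v_0\in X$, and pull back the principal bundle $SU(n,1;\F)\to X$, $g\mapsto gv_0$, to a bundle $\widehat D\to D$.
The left-invariant vector fields lift to $\widehat D$, and those in $\su(m,1;\F)$ are complete.
For a null vector $\eta\perp v_0$, consider the element
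\[
T_\eta:x\longmapsto\eta\ip{v_0}x-v_0\ip\eta x
\]
of $\su(n,1;\F)$.
We have $\exp(\tau T_\eta)v_0=v_0+\tau\eta$ for $\tau\in\R$.
So the integral curves of $T_\eta$ lie over straight lines in null leaves, and $T_\eta$ is complete on $\widehat D$.
The elements $T_\eta$ and $\su(m,1;\F)$ generate $\su(n,1;\F)$.
A finite-dimensional Lie algebra of vector fields generated by complete fields consists of complete fields, by a theorem of Palais \cite[Ch.~IV]{Pal}.
Hence $\widehat D\to SU(n,1;\F)$ is a covering, and so is $f$.
As $X$ is simply connected, we are in case (i).

\medskip
\emph{Suppose that some null leaf has an ideal point, of direction $u$.}
Let $\N$ be the manifold of pairs $(y,\eta\F)\in D\times\partial Y$ with $\eta\perp f(y)$.
It is a bundle over $D$ with fibre $S^{dm-1}$, so it is connected.
The pairs with $\eta\F=u$ form a closed submanifold of codimension $dm-1+d\geq2$.
Its complement $\N^*$ is therefore connected.

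A point of $\N^*$ determines the null leaf through $y$ with data $(f(y),\eta)$.
It also determines the number $p_0$ with $f(y)+\eta p_0\in u^\perp$, which depends continuously on $(y,\eta)$.
Let $\Omega\subset\N^*$ be the set of points whose null leaf has an ideal point of direction $u$.
It is non-empty by assumption.

The set $\Omega$ is open.
Indeed, join $y$ to the ideal point by a path of finite length, and apply Lemma~\ref{lem:move}(a) with $v'=f(y')$ for $(y',\eta')$ near $(y,\eta)$.
The new path starts near $y$, so it lies in the null leaf through $y'$.
The same argument applies to any direction in place of $u$.

The set $\Omega$ is closed in $\N^*$.
Indeed, let $(y,\eta\F)\in\N^*$ be a limit of points of $\Omega$.
For each of these points, the segment from $0$ to $p_0$ does not lift, by Lemma~\ref{lem:leaf}(2).
Since lifting a compact segment is an open condition, the limit segment does not lift from $y$.
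So the null leaf of $(y,\eta\F)$ has an ideal point, of some direction $u'$.
By openness, the nearby null leaves have ideal points of direction $u'$ too.
Proposition~\ref{prop:one} gives $u'=u$.

Thus $\Omega=\N^*$.
Every $y\in D$ occurs in a point of $\N^*$, so Lemma~\ref{lem:leaf}(2) shows that $f(D)\cap u^\perp=\emptyset$.

\medskip
\emph{Uniqueness.}
Suppose that $f(D)$ also misses $\tilde u^\perp$, where $\tilde u\in\partial Y$.
Fix $y\in D$ and put $v=f(y)$.
The lines $u$ and $\tilde u$ have generators $v+z$ and $v+\tilde z$, where $z,\tilde z\in v^\perp$ and $\ip zz=\ip{\tilde z}{\tilde z}=-1$.
Let $\eta\perp v$ be a non-zero null vector.
The line $v+\eta\F$ meets $u^\perp$ and $\tilde u^\perp$ at
\[
p_0=-\ip z\eta^{-1}\qquad\text{and}\qquad\tilde p_0=-\ip{\tilde z}\eta^{-1}.
\]
The segment from $0$ to $\tilde p_0$ does not lift from $y$.
By Lemma~\ref{lem:leaf}(1), it contains $p_0$.
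Hence $\ip{\tilde z}\eta$ is equal to $\ip z\eta$ times a real number in $(0,1]$.

Write $\tilde z=zx+w$ with $x\in\F$ and $w\perp z$, so that $|x|^2=1+|w|^2$.
Take $\eta=z\pm e$, where $e$ is a unit vector orthogonal to $v$ and $z$.
Then $\ip z\eta=-1$, and we obtain $\bar x\mp\ip we\in(0,1]$ for both signs.
Averaging gives $x\in(0,1]$.
Therefore $x=1$ and $w=0$, that is, $\tilde u=u$.
\end{proof}

This completes the proofs of Theorem~\ref{thm:fol} and Theorem~\ref{thm:main}.

\section{Examples}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
The subgroup $H'=SU(p,1;\F)$ is cocompact in $U(p,1;\F)\times U(r;\F)$.
Apply Theorem~\ref{thm:main} with $m=p$, $\h_1=0$ and $\fl=\su(p+1,1;\F)$.
\end{proof}

The proof applies equally to the quotient of $U(p+r,1;\F)$ by its center, which acts effectively.
This is the form needed in Example~\ref{ex:dS}.

\begin{proof}[Proof of Corollary~\ref{cor:nonsym}]
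In (1)--(5), $G$ contains a product of two diagonal blocks.
The first block is $U(m+1,1;\F)$, $SL(m+2,\F)$, $SO(m+2,\C)$, $Sp(m+2,\R)$ or $Sp(m+2,\C)$, and the second contains $H_1$.
The first block contains $SU(m+1,1;\F)$, where $\F=\R,\C,\Ha$ in (3), (4), (5) respectively.
The rank-one factor of $H$ is the standard subgroup $SU(m,1;\F)$ of this group.
So Theorem~\ref{thm:main} applies with $H'=H$.

In (6), let $\fl$ be the complex span of $\h$.
Then $(\fl,\h)\simeq(\mathfrak{sl}(2,\C),\mathfrak{sl}(2,\R))\simeq(\so(3,1),\so(2,1))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prod}]
If (iii) holds, a torsion-free uniform lattice in that product, which exists by Borel \cite{Bor}, gives (ii).
Clearly (ii) implies (i).

Assume (i).
We may suppose that $\h$ is stable under the standard Cartan involution.
Let $\h^{(1)},\dots,\h^{(l)}$ be the non-compact simple ideals of $\h$, and let $H'$ be the closed connected subgroup which they generate.
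It is cocompact in $H$.
Let $I_j$ be the set of indices $i$ such that $\h^{(j)}$ projects non-trivially to $\so(n_i,1)$.

A non-compact simple subalgebra of $\so(n_i,1)$ which is stable under the Cartan involution is generated by its non-compact part, which is a subspace of $\R^{n_i}$.
It is therefore conjugate to a block $\so(m,1)$ with $m\geq2$, and its centralizer is compact.
It follows that $\h^{(j)}\simeq\so(m_j,1)$ for some $m_j\geq2$, and that the sets $I_j$ are pairwise disjoint.

Suppose that, for some $j$, we have $m_j<n_i$ for all $i\in I_j$.
Every automorphism of $\so(m_j,1)$ is induced by $O(m_j,1)$.
So each projection $\h^{(j)}\to\so(n_i,1)$, $i\in I_j$, extends to an embedding of $\so(m_j+1,1)$.
The diagonal of these embeddings is a subalgebra $\fl$ which contains $\h^{(j)}$ and commutes with the other ideals of $\h'$.
This contradicts Theorem~\ref{thm:main}.

Hence, for each $j$, there is $i_j\in I_j$ with $n_{i_j}=m_j$.
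The projection of $H'$ to the product of the factors with indices $i_1,\dots,i_l$ is surjective and has finite kernel.
So the product of the remaining factors acts properly and transitively on $G/H'$, and hence on $G/H$.
\end{proof}

\section{Some remarks}

The transverse volume cannot be omitted from Theorem~\ref{thm:fol}, and case (ii) of Proposition~\ref{prop:dich} does occur.

\begin{ex}
Let $\F=\R$, and let $P\subset SO_o(n,1)$ be the stabilizer of a null line $u$.
It acts transitively on each component of $X\smallsetminus u^\perp$, with stabilizer $SO(n-1)$.
The weak stable leaves of the geodesic flow of a closed hyperbolic $n$-manifold are also modelled on $P/SO(n-1)$.
So they form an $X$-foliation of the unit tangent bundle, and every leaf is of type (ii).
This foliation has no invariant transverse volume.
\end{ex}

The direction of the enlargement also matters.
The space $SO(2k,2)/SO(2k,1)$ has compact Clifford--Klein forms, and so do $SU(2k,2)/SU(2k,1)$ and the corresponding symmetric space; see \cite{Kob89,KMT}.
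In these cases the null leaves can still be defined, but the space $V$ of Section~\ref{sec:null} is indefinite, and Step 1 of Proposition~\ref{prop:one} no longer forces $\lambda=0$.

Finally, we list the cases of the maximality principle which remain out of reach.
\begin{enumerate}[(1)]
\item The pairs $(\su(2,1;\F),\su(1,1;\F))$ with $\F=\C$ or $\Ha$, and the pair $(\mathfrak f_{4(-20)},\so(8,1))$.
Here $V$ has dimension one, so the rotation used in Proposition~\ref{prop:one} is not available.
\item The rank-one pairs which are not of block type, such as $(\su(m,1),\so(m,1))$.
Here the null leaves carry a sub-Riemannian structure instead of a flat one.
\item Enlargements of a simple factor of higher real rank.
Here Lemma~\ref{lem:ideal} fails, because the uniform neighbourhoods shrink at different rates in different directions.
In particular, our method does not decide whether a compact manifold of signature $(2,2)$ can have constant non-zero curvature.
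\end{enumerate}

\end{document}
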